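# Null stress tensors and singularities of wave maps into negatively curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that wave maps from Minkowski space $\mathbb R^{1+d}$ into closed manifolds of negative curvature can become singular in finite time for every $d\ge3$. The target can be five-dimensional, with curvature arbitrarily close to $-1$. It can also be an arbitrarily $C^k$-small perturbation of any closed hyperbolic manifold of large dimension. Singularities with negatively curved targets were previously known for $d\ge7$, and they do not occur for $d\le2$.

*Keywords: wave maps, negative curvature, blow-up, stress-energy tensor, Nash embedding theorem.*

## 1. Introduction

A **wave map** is a map $\Phi$ from Minkowski space $\mathbb R^{1+d}$ to a Riemannian manifold $(N,g)$ which is critical for the action $\int(|\nabla_x\Phi|_g^2-|\partial_t\Phi|_g^2)\,dx\,dt$. Wave maps are the Lorentzian counterpart of harmonic maps. Smooth Cauchy data determine a smooth wave map for a short time. The basic problem is to decide for which $d$ and $N$ it stays smooth forever.

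For harmonic maps and their heat flow, negative curvature of the target excludes singularities in every dimension [E-S1964]. The same holds for wave maps when $d\le2$. For $d=2$ this was proved for closed negatively curved targets by Sterbenz and Tataru [S-T2010], and for hyperbolic spaces by Krieger and Schlag [K-S2012] and by Tao [Tao2009].

For $d=3$, Shatah [Shatah1988] found a self-similar singularity with values in a sphere. Cazenave, Shatah and Tahvildar-Zadeh [C-S-T1998] showed that negatively curved targets also allow singularities when $d\ge7$. Donninger and Glogić [D-G2019] gave stable examples for $d\ge8$. These negatively curved examples are equivariant self-similar maps into rotationally symmetric targets.

This leaves a natural question: **does negative curvature of the target prevent singularities of wave maps when $3\le d\le6$?** To our knowledge it has remained open in each of these dimensions, including the physical one, $d=3$.

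In the Main Theorem (section 5) we answer it in the negative. For every $d\ge3$ we construct a wave map with smooth data, constant outside a ball, whose first singularity is a single point. The target is closed and its curvature is as close to $-1$ as we please. In large target dimension the metric can even be an arbitrarily small perturbation of a prescribed hyperbolic metric. As a consequence, global regularity holds for all closed negatively curved targets if and only if $d\le2$. We do not settle the case of constant curvature, and we make no claim about the stability of our singularities.

Our method has a parallel in Lê's embedding theorem for statistical manifolds [Lê2007], where a metric and a cubic form are induced simultaneously. There the Nash theorem supplies the metric, and the Nash map is put in a position where the cubic form does not detect it. A large constant absorbs the remaining interaction, and the resulting large flat piece is wound into the fixed target.

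In part b) of the Main Theorem we take similar steps, with the wave map equation in place of the cubic form. We prescribe the induced metric to have zero Minkowski trace, so that the equation does not detect the bending of a horosphere. We then enlarge the map by a constant factor and wind the horosphere into a closed manifold. No theorem of [Lê2007] is needed in the proofs.

Two ideas are borrowed from other work. Tao [Tao2016] obtained blow-up for a defocusing semilinear wave system by prescribing the stress-energy tensor of a discretely self-similar solution and applying the Nash theorem. The slow warping in Theorem 5.1, and its transplantation to a finite cover, follow Farrell and Jones [F-J1989].

## 2. Wave maps and singular profiles

In this section we recall the wave map equation and its conservation law. We then reduce the construction of a singularity to that of a dilation invariant solution.

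**2.1. The stress tensor.** Let $\eta=-dt^2+|dx|^2$. Greek indices are raised with $\eta$. We write $\Box=\partial^\alpha\partial_\alpha$, and $\operatorname{tr}H=\eta^{\alpha\beta}H_{\alpha\beta}$ for a symmetric 2-tensor $H$. A map $\Phi$ is a wave map if its **tension field**

$$\tau(\Phi)^a=\Box\Phi^a+\Gamma^a_{bc}(\Phi)\,\partial^\alpha\Phi^b\,\partial_\alpha\Phi^c$$

vanishes. For any smooth map $\Phi$, differentiating $H=\Phi^*g$ gives the standard identity (cf. [B-E1981])

$$\partial^\alpha\Big(H_{\alpha\beta}-\tfrac12(\operatorname{tr}H)\,\eta_{\alpha\beta}\Big)=g\big(\tau(\Phi),\partial_\beta\Phi\big).\tag{2.1.1}$$

We call $\Phi$ **null** if $\operatorname{tr}\Phi^*g=0$. Being a null wave map is unaffected by multiplying $g$ by a positive constant.

**2.2. Lemma.** *Let $u$ be a null wave map into $(M,\gamma)$. Let $g$ be a metric on $\mathbb R\times M$ which equals $dz^2+e^{2z}\gamma$ near the image of $\Phi=(0,u)$. Then $\Phi$ is a null wave map for $g$.*

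*Proof.* The nonzero Christoffel symbols of $dz^2+e^{2z}\gamma$ are those of $\gamma$, together with $\Gamma^z_{ab}=-e^{2z}\gamma_{ab}$ and $\Gamma^a_{bz}=\Gamma^a_{zb}=\delta^a_b$. Hence

$$\tau(\Phi)=\tau(u)-(\operatorname{tr}u^*\gamma)\,\partial_z=0.$$

Moreover $\Phi^*g=u^*\gamma$. $\Box$

**2.3. The Cauchy problem** (see [S-S1998]). *Let $N$ be closed. Smooth Cauchy data which are constant, with zero velocity, outside a ball determine a smooth wave map on some time interval. The length of this interval is bounded below if the ball is fixed and the data are bounded in every $C^j$. Two smooth wave maps on a truncated light cone coincide if they have the same Cauchy data on its base.*

**2.4. Singular profiles.** Put

$$W=\mathbb R^{1+d}\setminus\{0\},\qquad W_-=W\cap\{t\le0\}.$$

Smoothness on $W_-$ means smoothness up to the boundary. A **singular profile** in $(N,g)$ is a nonconstant smooth wave map $\Phi_0:W_-\to N$ such that $\Phi_0(2p)=\Phi_0(p)$ for all $p$. Such a map has no limit at the origin, even from the side $t<0$.

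**2.5. Lemma.** *Let $\Phi_0$ be a singular profile in a closed manifold $(N,g)$. Then there are $t_0>0$ and a smooth wave map*

$$\Phi:\big([-t_0,0]\times\mathbb R^d\big)\setminus\{0\}\to N$$

*which equals $\Phi_0$ for $|x|\le1$ and is constant for $|x|\ge4$.*

*Proof.* Choose a smooth function $\chi:\mathbb R^d\to[0,1]$ supported in $\{1/2<|x|<3\}$ and equal to $1$ on $\{1\le|x|\le2\}$. The map

$$\Psi(t,x)=\Phi_0\big(\chi(x)t+\chi(x)-1,\ \chi(x)x\big)\tag{2.5.1}$$

is smooth on $[-1,0]\times\mathbb R^d$, since the argument of $\Phi_0$ always lies in $W_-$. It is constant for $|x|\ge3$ and equals $\Phi_0$ for $1\le|x|\le2$.

The Cauchy data of $\Psi$ at time $-t_0$ are bounded in every $C^j$, uniformly for $0<t_0<1/4$. By 2.3, for small $t_0$ they determine a smooth wave map $\Psi'$ on $[-t_0,0]\times\mathbb R^d$. By uniqueness in cones, $\Psi'=\Phi_0$ for $5/4\le|x|\le7/4$, and $\Psi'$ is constant for $|x|\ge4$. We take $\Phi=\Phi_0$ for $|x|\le3/2$ and $\Phi=\Psi'$ for $|x|\ge3/2$. $\Box$

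## 3. Null stress tensors on Minkowski space

In this section we solve the linear part of the problem, which is to find the metric that the profile will induce.

**3.1. Definition.** A **null stress tensor** is a smooth symmetric 2-tensor $H$ on $W$ which is positive definite, is invariant under $p\mapsto2p$, and satisfies

$$\operatorname{tr}H=0,\qquad\partial^\alpha H_{\alpha\beta}=0.$$

In components, the invariance reads $H_{\alpha\beta}(2p)=\frac14H_{\alpha\beta}(p)$.

Throughout we write $r=|x|$ and $D=t^2+r^2$.

**3.2. Proposition.** *A null stress tensor exists for every $d\ge3$.*

*Proof.* We look for $H$ in the form

$$H^{00}=E,\qquad H^{0i}=J\,\frac{x_i}{r},\qquad H^{ij}=\Theta\,\delta_{ij}+(P-\Theta)\frac{x_ix_j}{r^2},$$

where $E,J,P$ are functions of $(t,r)$ and $\Theta=(E-P)/(d-1)$. This choice of $\Theta$ makes the trace vanish. For $r>0$ the equations $\partial_\alpha H^{\alpha\beta}=0$ become

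$$\partial_tE+r^{1-d}\,\partial_r(r^{d-1}J)=0,\qquad\partial_tJ+r^{-d}\,\partial_r(r^dP)-\frac Er=0.$$

For any function $a(t,r)$, put $b=r^{-1}\partial_ra$. Then both equations are solved by

$$E=r^{1-d}\,\partial_rb,\qquad J=-r^{1-d}\,\partial_tb,\qquad P=r^{-d}\,(b+\partial_t^2a).$$

We take $a=r^{d+2}/D$, so that $b=(d+2)r^d/D-2r^{d+2}/D^2$. With $s=t^2/D\in[0,1]$ we obtain

$$E=\frac{d(d-2)+4(d-2)s+8s^2}{D},\qquad J=\frac{2tr\,(d-2+4s)}{D^2},\qquad P=\frac{d-2+12s-8s^2}{D}.$$

Since $1-s=r^2/D$, we have

$$\frac{P-\Theta}{r^2}=\frac{dP-E}{(d-1)r^2}=\frac{8(d+1)}{d-1}\cdot\frac{s}{D^2}.$$

Thus $H$ is smooth on all of $W$, and the conservation law extends to the axis $r=0$ by continuity. The components of $H$ are homogeneous of degree $-2$.

It remains to check positivity. Clearly $E>0$. For $d\ge3$,

$$(d-1)D\,\Theta=(d-1)(d-2)+4(d-5)s+16s^2\ \ge\ 1+(1-4s)^2>0.$$

Finally, using $D^2J^2=4s(1-s)(d-2+4s)^2$, we find

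$$D^2(EP-J^2)=d(d-2)^2+12d(d-2)s-4(d-2)(d-4)s^2+32s^3.$$

This is positive, because $12ds\ge4(d-4)s^2$ on $[0,1]$. So the matrix $(H^{\alpha\beta})$ is positive definite. Lowering the indices only changes the sign of the entries $H^{0i}$, which preserves positivity. $\Box$

**3.3. The quotient manifold.** Let

$$X=W/(p\sim2p)\cong S^1\times S^d,$$

and let $\pi:W\to X$ be the projection. The image $X_-$ of $W_-$ is diffeomorphic to the product of $S^1$ with a closed $d$-ball. A null stress tensor $H$ descends to a Riemannian metric on $X$, which we also denote by $H$.

**3.4. Proposition.** *The map $\pi:W\to(X,H)$ is a null wave map.*

*Proof.* By (2.1.1), $\tau(\pi)$ is orthogonal to all the vectors $\partial_\beta\pi$. These vectors span the tangent space of $X$. $\Box$

## 4. Monotone energy and obstructions to null stress tensors

The next two propositions show the limits of the construction. They are not used in section 5.

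**4.1. Proposition.** *There is no null stress tensor for $d\le2$.*

*Proof.* For $t<0$ let $\mathcal E(t)=\int_{|x|\le-t}H_{00}\,dx>0$. The conservation law gives

$$\mathcal E'(t)=\int_{|x|=-t}(H_{0r}-H_{00}).$$

Since $H$ is positive definite and traceless, $H_{0r}^2<H_{00}H_{rr}\le H_{00}^2$. Hence $\mathcal E$ is strictly decreasing. On the other hand, dilation invariance gives $\mathcal E(-2)=2^{d-2}\mathcal E(-1)$. So $d>2$. $\Box$

**4.2. Proposition.** *No wave map from $W_-$ to a hyperbolic manifold induces a null stress tensor.*

*Proof.* Lift such a map $\Phi$ to the hyperboloid model of $\mathbb H^n$, where the equation is $\Box\Phi=(\operatorname{tr}H)\Phi$. As $\operatorname{tr}H=0$, the lift solves the linear wave equation. Its derivatives are therefore bounded in the cone $\{|x|\le-t,\ -1\le t<0\}$. This contradicts $H_{00}(2^{-j}p)=4^jH_{00}(p)$. $\Box$

Thus our method has to perturb the hyperbolic metric. We now show that an arbitrarily small perturbation is enough.

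## 5. Existence of singular wave maps into negatively curved manifolds

**Main Theorem.** *Let $d\ge3$ and $\varepsilon>0$, put $\ell=d+1$, and let $(N_0,g_0)$ be a closed hyperbolic manifold of dimension $n$.*

*a) If $n\ge d+2$, then some finite cover $N$ of $N_0$ carries a smooth metric $g$, with sectional curvature in $[-1-\varepsilon,-1+\varepsilon]$, for which there is a singular profile.*

*b) If $k\ge2$ and $n>\max\{\ell(3\ell+11)/2,\ 2k\ell+1\}$, then $N=N_0$ itself carries a smooth metric $g$, with $\|g-g_0\|_{C^k}<\varepsilon$, for which there is a singular profile.*

*In both cases there is a smooth wave map $([-t_0,0]\times\mathbb R^d)\setminus\{0\}\to(N,g)$ which is constant for $|x|\ge4$ and has no limit at the origin.*

For small $\varepsilon$ the metric in b) is of course negatively curved. For $d=3$ and $k=2$, part b) applies to all $n\ge47$.

We deduce part a) from Theorem 5.1, and part b) from Theorems 5.3 and 5.4. Fix a null stress tensor $H$, which exists by Proposition 3.2. We write hyperbolic space as

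$$\mathbb H^n=\mathbb R\times\mathbb R^{n-1},\qquad g_0=dz^2+e^{2z}|dy|^2 .$$

For a tensor $\gamma=\gamma_{ab}(y)\,dy^ady^b$ on $\mathbb R^{n-1}$ and $R\ge1$ we put

$$\gamma_R=\gamma_{ab}(y/R)\,dy^ady^b .$$

If $u$ is a null wave map for a metric $\gamma$, then $Ru$ is a null wave map for $\gamma_R$, and $(Ru)^*\gamma_R=R^2u^*\gamma$.

**5.1. Theorem.** *Let $n\ge d+2$ and $\varepsilon>0$. There is a metric $g$ on $\mathbb H^n$ which equals $g_0$ outside a compact set, has sectional curvature in $[-1-\varepsilon,-1+\varepsilon]$, and admits a singular profile $\Phi_0$ with $\Phi_0^*g=R^2H$ for some $R>0$.*

*Proof.* Embed $X_-$ in $\mathbb R^{d+1}$ as a tube around a circle. Extend $H$ to a metric on $\mathbb R^{d+1}$ which is Euclidean outside a compact set. If $n>d+2$, take the product with $\mathbb R^{n-d-2}$ and interpolate to the Euclidean metric away from $\mathbb R^{d+1}\times\{0\}$.

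We obtain a metric $\gamma=|dy|^2+\kappa$ on $\mathbb R^{n-1}$, with $\kappa$ compactly supported, in which $(X_-,H)$ is totally geodesic. By Proposition 3.4, the map $u:W_-\to X_-\subset(\mathbb R^{n-1},\gamma)$ is a null wave map with $u^*\gamma=H$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, supported in $(-1,1)$, and equal to $1$ near $0$. For $L\ge1$ and $R\ge e^L$ define

$$g=dz^2+e^{2z}\big(|dy|^2+\chi(z/L)\,\kappa_R\big).$$

This metric equals $g_0$ outside a compact subset of $\{|z|<L\}$, and it equals $dz^2+e^{2z}\gamma_R$ near $z=0$. By Lemma 2.2, $\Phi_0=(0,Ru)$ is a singular profile with $\Phi_0^*g=R^2H$.

We estimate the curvature at a point $(z_0,y_0)$ with $|z_0|\le L$. The matrix $c(z,y)=I+\chi(z/L)\kappa(y/R)$ is a convex combination of $I$ and $\gamma(y/R)$. So its eigenvalues lie in a compact subinterval of $(0,\infty)$ which is independent of $L$ and $R$. Introduce coordinates $(z',y')$ by

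$$z=z_0+z',\qquad y=y_0+e^{-z_0}c(z_0,y_0)^{-1/2}y' .$$

Then $g=dz'^2+e^{2z'}c'_{ab}\,dy'^ady'^b$ with $c'(0)=I$. The first and second derivatives of $c'$ at $0$ are $O(L^{-1}+e^LR^{-1})$, uniformly in $(z_0,y_0)$.

Thus the 2-jet of $g$ at this point differs from that of the hyperbolic metric $dz'^2+e^{2z'}|dy'|^2$ by $O(L^{-1}+e^LR^{-1})$. The curvature tensor is a smooth function of the 2-jet. It now suffices to choose first $L$ and then $R$ large. $\Box$

The metric of Theorem 5.1 has almost constant curvature, but the difference $g-g_0$ is not small. To make it small we induce $H$ from the flat metric of the horosphere.

**5.2. The Nash embedding theorem** [Nash1956]. *Every closed smooth Riemannian manifold of dimension $\ell$ has a smooth isometric embedding into $\mathbb R^{\ell(3\ell+11)/2}$.*

Assume $n>\ell(3\ell+11)/2$ and fix an isometric embedding of $(X,H)$ into $\mathbb R^{n-1}$. Let $Y$ be its image, and let $u:W\to\mathbb R^{n-1}$ be its composition with $\pi$. Put

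$$Y_R=\{0\}\times RY\subset\mathbb H^n .$$

Distances and norms on $\mathbb H^n$ refer to $g_0$.

**5.3. Theorem.** *For every $k\ge1$ there is a constant $C$ with the following property. For all $R\ge1$ and $0<\delta\le1$ there is a smooth symmetric 2-tensor $h$, compactly supported in the open $\delta$-neighborhood of $Y_R$, such that*

$$\|h\|_{C^k}\le C\,\delta^{1-k}R^{-1},$$

*and such that $(0,Ru):W\to\mathbb H^n$ is a wave map for $g_0+h$ whenever this tensor is positive definite.*

*Proof.* By (2.1.1), the vector $\Box u$ is normal to $Y$. The field $D\,\Box u$ is invariant under $p\mapsto2p$, so it defines a smooth normal field along $Y$. Using a tubular neighborhood, choose $\nu\in C_c^\infty(\mathbb R^{n-1})$ with

$$\nu|_Y=0,\qquad(\nabla\nu)\circ u=D\,\Box u .$$

The tensor $-dt^2/D$ is also invariant under $p\mapsto2p$. Hence there is a compactly supported smooth symmetric tensor $Q$ on $\mathbb R^{n-1}$ with $u^*Q=-dt^2/D$. In particular $\operatorname{tr}u^*Q=1/D$.

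Near $Y$ the tensor $\gamma=|dy|^2+2\nu Q$ is a metric, and $u^*\gamma=H$. At points of $Y$ its Christoffel symbols are

$$\Gamma^a_{bc}=Q_{ac}\,\partial_b\nu+Q_{ab}\,\partial_c\nu-Q_{bc}\,\partial_a\nu .$$

Since $\nu\circ u=0$, the first two terms do not contribute to the tension field of $u$. Therefore

$$\tau(u)=\Box u-(\operatorname{tr}u^*Q)\,(\nabla\nu)\circ u=0 .$$

So $u$ is a null wave map for $\gamma$. Put

$$h'=2e^{2z}\,\nu(y/R)\,Q_{ab}(y/R)\,dy^ady^b .$$

Then $g_0+h'=dz^2+e^{2z}\gamma_R$, and by Lemma 2.2 the map $(0,Ru)$ is a wave map for this metric.

The unit neighborhood of $Y_R$ lies in the slab $|z|\le1$. There $g_0$ is uniformly equivalent to the Euclidean metric, and its coefficients have bounded derivatives of all orders. Each $y$-derivative of the coefficients of $h'$ gains a factor $R^{-1}$, and $\nu(y/R)$ vanishes on $RY$. Hence in that neighborhood

$$|h'|\le CR^{-1}\operatorname{dist}(\cdot,Y_R),\qquad|\nabla^jh'|\le CR^{-1}\quad(1\le j\le k).$$

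Let $\zeta$ be the indicator function of the $\delta/2$-neighborhood of $Y_R$, mollified by a radial kernel of radius $\delta/4$. Then $\zeta=1$ near $Y_R$, the support of $\zeta$ lies in the open $\delta$-neighborhood, and $|\nabla^j\zeta|\le C\delta^{-j}$ for $j\le k$. By the Leibniz rule, $h=\zeta h'$ has the required properties. $\Box$

Taking $\delta=1$ and $R\to\infty$, we already obtain singular profiles for compactly supported perturbations of $\mathbb H^n$ which tend to zero with all derivatives. For a fixed closed target, the large set $Y_R$ must be wound into it without coming too close to itself.

**5.4. Theorem.** *Let $N_0=\Lambda\backslash\mathbb H^n$ be a closed hyperbolic manifold. There are $c_0,\delta_0>0$ with the following property. If $0<\delta\le\delta_0$ and $Z\subset\mathbb H^n$ is a finite set with*

$$|Z|^2\,\delta^{n-1}<c_0,$$

*then there is an isometry $A$ of $\mathbb H^n$ such that the covering map $\mathbb H^n\to N_0$ is injective on the open $2\delta$-neighborhood of $A(Z)$.*

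*Proof.* Let $\sigma>0$ be the minimal displacement of the nontrivial elements of $\Lambda$, and put $\delta_0=\min(\sigma,1)/8$. Constants below depend only on $N_0$.

If injectivity fails for $A$, then for some $p,q\in Z$ we have

$$\operatorname{dist}(Aq,\lambda Ap)<4\delta\quad\text{for some }\lambda\in\Lambda\setminus\{1\}.\tag{5.4.1}$$

This condition depends only on the coset $\Lambda A$. We choose the coset at random, according to the invariant probability measure on the compact space $\Lambda\backslash\operatorname{Isom}(\mathbb H^n)$.

Fix $p,q$ and put $\rho=\operatorname{dist}(p,q)$. Represent each coset so that $o=Ap$ lies in a fixed fundamental domain. The measure is invariant under right multiplication by the stabilizer of $p$. Hence, given $o$, the point $Aq$ is uniformly distributed on the sphere $S$ of radius $\rho$ about $o$.

Condition (5.4.1) says that $Aq$ lies in one of the balls $B(\lambda o,4\delta)$ with $\lambda\ne1$. If such a ball meets $S$, then

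$$\rho\ge\sigma/2,\qquad\operatorname{dist}(o,\lambda o)\le\rho+1 .$$

The balls $B(\lambda o,\sigma/2)$ are disjoint. By comparing volumes, at most $Ce^{(n-1)\rho}$ of the balls $B(\lambda o,4\delta)$ meet $S$.

Two points of $S$ which subtend an angle $\theta$ at $o$ have distance $\rho'$ given by

$$\sinh(\rho'/2)=\sinh\rho\,\sin(\theta/2).$$

So each of these balls covers a fraction at most $C(\delta/\sinh\rho)^{n-1}$ of $S$. Since $\rho\ge\sigma/2$, we have $e^\rho\le C\sinh\rho$.

Thus (5.4.1) has probability at most $C\delta^{n-1}$, whatever the value of $\rho$. Summing over all pairs $p,q$, injectivity fails with probability at most $C|Z|^2\delta^{n-1}$. This is less than $1$ if $c_0$ is small. $\Box$

*Proof of Main Theorem.* Write $N_0=\Lambda\backslash\mathbb H^n$.

a) Take $g$ and $\Phi_0$ from Theorem 5.1. Choose an open ball $B\subset\mathbb H^n$ containing the support of $g-g_0$ and the compact image of $\Phi_0$. Only finitely many $\lambda\in\Lambda\setminus\{1\}$ satisfy $\lambda B\cap B\ne\emptyset$.

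The group $\Lambda$ is finitely generated and linear, hence residually finite by Malcev's theorem. So it has a subgroup $\Lambda'$ of finite index containing none of these elements. The ball $B$ embeds in $N=\Lambda'\backslash\mathbb H^n$. We equip $N$ with the metric $g$ on the image of $B$ and with the hyperbolic metric elsewhere. The projection of $\Phi_0$ is a singular profile in $N$.

b) Since $n>2k\ell+1$, we can choose $\beta$ with

$$\frac{2\ell}{n-1-2\ell}<\beta<\frac1{k-1}.$$

Put $\delta=R^{-\beta}$. The induced metric on $Y_R$ is $R^2H$, so $Y_R$ has a $\delta$-net $Z$ with $|Z|\le C(R/\delta)^\ell$. As $R\to\infty$,

$$|Z|^2\delta^{n-1}\le CR^{2\ell-\beta(n-1-2\ell)}\to0,\qquad\delta^{1-k}R^{-1}=R^{\beta(k-1)-1}\to0 .$$

For large $R$, Theorem 5.4 gives an isometry $A$ such that $A$, followed by the covering map, embeds the open $\delta$-neighborhood of $Y_R$ in $N_0$.

Push forward the tensor $h$ of Theorem 5.3 by this embedding, extend it by zero, and add it to $g_0$. For large $R$ the result is a smooth metric $g$ with $\|g-g_0\|_{C^k}<\varepsilon$. The embedding is isometric from $g_0+h$ to $g$. So its composition with $(0,Ru)$, restricted to $W_-$, is a singular profile in $(N_0,g)$.

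The last assertion of the theorem follows from Lemma 2.5. $\Box$

**5.5. Corollary.** *For every $\varepsilon>0$ there is a closed five-dimensional manifold $(N,g)$, with sectional curvature in $[-1-\varepsilon,-1+\varepsilon]$, which has the following property. For every $d\ge3$ there are smooth Cauchy data on $\mathbb R^d$, constant with zero velocity outside a ball, which have no global smooth wave map evolution into $(N,g)$. The same holds for the universal cover of $(N,g)$.*

*Proof.* Closed hyperbolic five-manifolds exist [Borel1963]. Let $\Phi_0$ be the singular profile given by part a) of the Main Theorem for $d=3$ and $n=5$.

Write $x=(x',x'')\in\mathbb R^3\times\mathbb R^{d-3}$. Choose a compactly supported smooth $\chi:\mathbb R^d\to[0,1]$ with $\chi=1$ for $|x|\le2$. Take the Cauchy data at $t=-1$ of the map

$$(t,x)\mapsto\Phi_0\big(\chi(x)t+\chi(x)-1,\ \chi(x)x'\big).$$

By 2.3, a smooth solution on $[-1,0]\times\mathbb R^d$ would equal $\Phi_0(t,x')$ in the cone $\{|x|\le-t,\ -1\le t<0\}$. But there $|\partial_t\Phi_0|_g^2=R^2H_{00}$, which is unbounded. So no such solution exists.

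These data lift to the universal cover, and a smooth solution there would project to a smooth solution in $N$. $\Box$

## References

[B-E1981] P. Baird and J. Eells, A conservation law for harmonic maps, Lecture Notes in Math. 894, Springer, 1981, 1–25.

[Borel1963] A. Borel, Compact Clifford–Klein forms of symmetric spaces, Topology 2 (1963), 111–122.

[C-S-T1998] T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang–Mills fields, Ann. Inst. H. Poincaré Phys. Théor. 68 (1998), 315–349.

[D-G2019] R. Donninger and I. Glogić, On the existence and stability of blowup for wave maps into a negatively curved target, Anal. PDE 12 (2019), 389–416.

[E-S1964] J. Eells and J. H. Sampson, Harmonic mappings of Riemannian manifolds, Amer. J. Math. 86 (1964), 109–160.

[F-J1989] F. T. Farrell and L. E. Jones, Negatively curved manifolds with exotic smooth structures, J. Amer. Math. Soc. 2 (1989), 899–908.

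[K-S2012] J. Krieger and W. Schlag, *Concentration Compactness for Critical Wave Maps*, European Mathematical Society, 2012.

[Lê2007] H. V. Lê, Monotone invariants and embeddings of statistical manifolds, in *Advances in Deterministic and Stochastic Analysis*, World Scientific, 2007, 231–254.

[Nash1956] J. Nash, The imbedding problem for Riemannian manifolds, Ann. of Math. 63 (1956), 20–63.

[Shatah1988] J. Shatah, Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model, Comm. Pure Appl. Math. 41 (1988), 459–469.

[S-S1998] J. Shatah and M. Struwe, *Geometric Wave Equations*, Courant Lecture Notes 2, 1998.

[S-T2010] J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension $2+1$, Comm. Math. Phys. 298 (2010), 231–264.

[Tao2009] T. Tao, Global regularity of wave maps III–VII, arXiv preprints, 2008–2009.

[Tao2016] T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system, Anal. PDE 9 (2016), 1999–2030.
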